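\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calP}{\mathcal{P}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\title{Parker's Conjecture for Confined Magnetic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

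\begin{document}
\maketitle

\begin{abstract}
We prove that a generic smooth divergence-free field, in any smooth bounded domain of $\R^3$ or on the torus, cannot be deformed into a magnetohydrostatic equilibrium by a smooth volume-preserving diffeomorphism. This is Parker's conjecture for confined fields. It was previously known within a certain open set of fields on axisymmetric toroidal domains. For Moffatt's magnetic relaxation equation, we show that the $L^2$ norm of the current is unbounded in time for generic $C^1$ data. We also obtain power-law growth of its H\"older norms for every smooth datum with a spiral null.
\end{abstract}

\section{Introduction}
In this paper, we ask which field-line topologies are compatible with the magnetohydrostatic equations
\begin{equation}\label{eq:mhs}
\begin{cases}
\curl V\times V=\nabla p,\quad \dv V=0, &\text{in } M,\\
V\cdot n=0, &\text{on }\p M.
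\end{cases}
\end{equation}
Here $M$ is either $\T^3=(\R/2\pi\Z)^3$ or the closure of a bounded connected domain of $\R^3$ with smooth boundary. We call a solution $V\in H^1(M)$ an \emph{equilibrium}. The same equations describe steady Euler flows.

In a perfectly conducting incompressible fluid the magnetic field is frozen in: $B(t)=(X_t)_*B_0$, where $X_t$ is the flow of the velocity and $h_*B:=(Dh\,B)\circ h^{-1}$. Arnold and Moffatt proposed to find equilibria of prescribed topology by letting such a field lose its energy through friction \cite{AKh,Mo}. A standard model on $\T^3$ is the magnetic relaxation equation
\begin{equation}\label{eq:mre}
\begin{cases}
\p_tB+u\cdot\nabla B=B\cdot\nabla u,\quad \dv B=0,\\
u=(-\Delta)^{-\gamma}\,\mathbb{P}(B\cdot\nabla B),
\end{cases}
\end{equation}
where $\mathbb P$ is the Leray projector. Beekie, Friedlander \& Vicol \cite{BFV} proved that for $\gamma>5/2$ smooth solutions are global and the velocity tends to zero. For $\gamma=0$ they also found special solutions whose current $j=\curl B$ grows without bound. Convergence to equilibrium, in this and related models, is known for particular classes of data \cite{BFV,CL,MN}.

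This leaves a basic question: \emph{does a typical field have an equilibrium to relax to?} Parker \cite{Pa} conjectured that it does not, and that the current must therefore concentrate. The conjecture underlies his theory of coronal heating; see the review \cite{PH}. For confined fields, Enciso \& Peralta-Salas \cite{EP} studied it in the following form: for generic $B$, there is no smooth volume-preserving diffeomorphism $h$ such that $h_*B$ solves \eqref{eq:mhs}.

Partial answers are available. Cieliebak \& Volkov \cite{CV} found an obstruction based on Reeb components. It gives a set of such fields that is dense in $H^s$ for $s<3/2$ \cite[Appendix A]{EP}. The closest result to ours is the main theorem of \cite{EP}. It shows that on an axisymmetric toroidal domain the conjectured behavior is \emph{locally} generic, namely residual in a Newhouse domain. In the opposite direction, Enciso, Pe\~nafiel-Tom\'as \& Peralta-Salas \cite{EPP} proved that every smooth divergence-free field on $\T^3$ is conjugate, by a volume-preserving H\"older homeomorphism, to a weak steady Euler flow of class $C^\alpha$ for some small $\alpha>0$.

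Our first main result proves the conjecture in every domain. Let $\calX$ be the Fr\'echet space of $C^\infty$ divergence-free fields on $M$ tangent to $\p M$. A property is \emph{generic} if it holds outside a meager set. A closed field line is \emph{elliptic} if the eigenvalues of its linearized return map (its multipliers) are not real. We denote by $\calE\subset\calX$ the open set of fields that have an elliptic closed line.

\begin{thm}\label{thm:main}
Let $M$ be $\T^3$ or the closure of any smooth bounded domain of $\R^3$.
\begin{enumerate}
\item For generic $B\in\calX$, there is no smooth volume-preserving diffeomorphism $h$ of $M$ such that $h_*B$ is an equilibrium.
\item For generic $B\in\calE$, there is no volume-preserving homeomorphism $h$, with $h$ and $h^{-1}$ H\"older continuous, such that $h_*B$ is an $H^1$ equilibrium (see Definition \ref{defn:push}).
\end{enumerate}
On $\T^3$, both statements also hold within the subspace of fields of zero mean.
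\end{thm}

\begin{rmk}
By \cite{EPP}, some regularity of the equilibrium is needed in the second statement. Parker's original setting has field lines anchored at two plates. We do not treat that boundary condition.
\end{rmk}

Our second main result shows that relaxation does concentrate the current. Let $\calX^1$ be the Banach space of $C^1$ divergence-free fields on $\T^3$. For $\gamma>5/2$, equation \eqref{eq:mre} is globally well-posed in $\calX^1$ (Lemma \ref{lem:energy}).

\begin{thm}\label{thm:current}
Let $\gamma>5/2$. For generic $B_0\in\calX^1$, the solution of \eqref{eq:mre} satisfies
\[
\limsup_{t\to\infty}\|j(t)\|_{L^2}=\infty .
\]
\end{thm}

\begin{rmk}
The quantity $\|j\|_{L^2}^2$ is the Ohmic heating per unit resistivity, which is the quantity of interest in Parker's theory. Genericity in Theorem \ref{thm:current} refers to the $C^1$ topology. We make no claim about the shape of the set where the current concentrates.
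\end{rmk}

Our approach comes from the work of Gancedo, Granero-Belinch\'on, Hu, Salguero \& Yao \cite{GGHSY} on gravity Stokes interfaces; see also \cite{KY}. There, a monotone energy makes the dissipation small along a sequence of times. A geometric key lemma then shows that a configuration with the frozen structure of the datum cannot have both small dissipation and bounded geometry. Our Key Lemma \ref{lem:key} is a magnetic counterpart at zero dissipation, and it enters both theorems above. The role of the symmetry assumption in \cite{GGHSY} is played by a tube of closed field lines, which we create by a small perturbation.

Our third main result carries out the quantitative form of that scheme. We say that $B_0$ has a \emph{spiral null} if it vanishes at a point where $\nabla B_0$ has eigenvalues $a\pm ib$ with $ab\ne0$. This condition is open in $C^1$.

\begin{thm}\label{thm:rate}
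Let $\gamma>5/2$, and let $B_0$ be a smooth divergence-free field on $\T^3$ with a spiral null. Then for every $\alpha\in(0,1)$ the solution of \eqref{eq:mre} satisfies
\[
\limsup_{t\to\infty}\; t^{-\frac{\alpha}{10+4\gamma}}\,\|j(t)\|_{C^\alpha}=\infty .
\]
\end{thm}

The paper is organized as follows. Section \ref{sec:prelim} collects facts on frozen-in fields, return maps and the magnetic energy. Section \ref{sec:static} contains the Key Lemma and the proof of Theorem \ref{thm:main}. Theorems \ref{thm:current} and \ref{thm:rate} are proved in Sections \ref{sec:current} and \ref{sec:rate}.

\section{Preliminaries on Frozen-in Fields}\label{sec:prelim}
Throughout, $\phi_t$ is the flow of $B$ and $(\nabla B)_{il}=\p_lB_i$. The flux form $\beta=\iota_B\mathrm{vol}$ is closed, and it restricts to an area form on any surface transverse to $B$. Return maps preserve this area form, so the two multipliers of a closed line have product $1$. The line is \emph{hyperbolic} if they lie off the unit circle. On $\T^3$, $B$ has zero mean exactly when $\beta$ is exact.

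\subsection{A Weak Formulation of Equivalence}
\begin{defn}\label{defn:push}
Let $B$ be a $C^1$ divergence-free field tangent to $\p M$, and let $h$ be a volume-preserving homeomorphism of $M$. For $V\in H^1$ we write $V=h_*B$ if, for every smooth function $\varphi$,
\begin{equation}\label{eq:push}
B\cdot\nabla(\varphi\circ h)=(V\cdot\nabla\varphi)\circ h
\end{equation}
in the sense of distributions in the interior of $M$. Given $N>0$ and a modulus of continuity $\omega$, we say that $B\in\calC(N,\omega)$ if there is an equilibrium $V=h_*B$ with $\|V\|_{H^1}\le N$, where $h$ and $h^{-1}$ have modulus $\omega$.
\end{defn}

When $h$ is a diffeomorphism, this is the usual push-forward.

\begin{lem}\label{lem:compact}
Let $B_n\to B$ in $C^1$. Let $V_n=(h_n)_*B_n$ be divergence-free and tangent to $\p M$, with $\|V_n\|_{H^1}\le N$ and with $h_n^{\pm1}$ of modulus $\omega$. Assume that $\curl V_n\times V_n-\nabla p_n\to0$ in distributions for some $p_n$. Then, along a subsequence, $h_n^{\pm1}\to h^{\pm1}$ uniformly and $V_n\rightharpoonup V$ in $H^1$, where $V=h_*B$ is an equilibrium. In particular $B\in\calC(N,\omega)$, and $\calC(N,\omega)$ is closed.
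\end{lem}
\begin{proof}
The limits exist by the Arzel\`a--Ascoli theorem and weak compactness, and $h$ preserves volume. By Rellich's theorem $V_n\to V$ in $L^4$, so $\curl V_n\times V_n\rightharpoonup\curl V\times V$ in $L^{4/3}$. The limit annihilates divergence-free test fields, hence it is a gradient. Approximating by continuous functions, we see that $g\circ h_n\to g\circ h$ in $L^2$ for every $g\in L^2$. Therefore \eqref{eq:push} passes to the limit.
\end{proof}

\subsection{Perturbations of Return Maps}
We will use the following standard device to modify field lines.

\begin{lem}\label{lem:box}
Let $D$ be a closed disk in the interior of $M$, transverse to $B\in\calX$, and let $t_0>0$ be small. Let $\Psi_n$ be area-preserving diffeomorphisms of $D$, supported in a fixed compact subset of its interior, with $\Psi_n\to\mathrm{id}$ in $C^\infty$. Then there are fields $B_n\to B$ in $\calX$, with the same mean as $B$ and equal to $B$ outside the box $\bigcup_{0<t<t_0}\phi_t(D)$, whose flow takes $z\in D$ to $\phi_{t_0}(\Psi_n(z))$ in time $t_0$.
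\end{lem}
\begin{proof}
In the coordinates $(z,t)\mapsto\phi_t(z)$ we have $B=\p_t$ and $\mathrm{vol}=dt\wedge\beta$. In area-preserving coordinates on $D$, the map $\Psi_n$ has a generating function $xY+S_n(x,Y)$, where $S_n$ is compactly supported and tends to zero. Let $\zeta(t)$ be smooth, equal to $0$ near $t=0$ and to $1$ near $t=t_0$. The functions $xY+\zeta(t)S_n$ define an isotopy from the identity to $\Psi_n$. It is generated by Hamiltonian fields $Y_n(z,t)$, compactly supported in the box and tending to zero in $C^\infty$. Set $B_n=\p_t+Y_n$. The mean is unchanged, because a divergence-free field supported in a topological ball has zero integral.
\end{proof}

Thus a return map $G$ can be replaced by $G\circ\Psi_n$. Every matrix in $SL_2(\R)$ with trace $\pm2$ is a limit of matrices with non-real eigenvalues. Taking for $\Psi_n$ the time-one maps of small cut-off quadratic Hamiltonians, we obtain:
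\begin{equation}\label{eq:nonhyp}
\text{if $B$ has a non-hyperbolic closed line in the interior of $M$, then $B\in\overline{\calE}$.}
\end{equation}

\subsection{Evolution of the Magnetic Energy}
\begin{lem}\label{lem:energy}
Let $\gamma>5/2$. Each $B_0\in\calX^1$ generates a unique global $C^1$ solution $B(t)=(X_t)_*B_0$ of \eqref{eq:mre}, bounded in $C^1$ on bounded time intervals. For each $t$, the map $B_0\mapsto B(t)$ is continuous on $\calX^1$, and
\begin{equation}\label{eq:stability}
\|X_t-X_t'\|_{C^2}\le C\big(t,\|B_0\|_{C^1},\|B_0'\|_{C^1}\big)\,\|B_0-B_0'\|_{L^\infty}.
\end{equation}
The dissipation $\delta(t):=\|\mathbb P(B\cdot\nabla B)\|_{\dot H^{-\gamma}}^2$ satisfies
\begin{equation}\label{eq:energy}
\frac12\|B(t)\|_{L^2}^2+\int_0^t\delta(s)\,ds=\frac12\|B_0\|_{L^2}^2 .
\end{equation}
\end{lem}
\begin{proof}
Smooth data have global smooth solutions by \cite{BFV}. Testing the equation with $B$ gives \eqref{eq:energy}. The map $B\otimes B\mapsto u$ is a Fourier multiplier of order $1-2\gamma<-4$, so
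\[
\|u\|_{C^1}\lesssim\|B\otimes B\|_{L^1},\qquad \|u\|_{C^2}\lesssim\|B\otimes B\|_{L^2},\qquad \|u\|_{C^3}\lesssim\|B\otimes B\|_{H^1}.
\]
Together with \eqref{eq:energy} and Gr\"onwall's inequality, these bound successively $\|B\|_{L^\infty}$, $\|B\|_{C^1}$ and $\|u\|_{C^3}$ in terms of $t$ and $\|B_0\|_{C^1}$. The difference $b=B-B'$ of two solutions satisfies
\[
\p_tb+u\cdot\nabla b=b\cdot\nabla u+B'\cdot\nabla(u-u')-(u-u')\cdot\nabla B',\qquad \|u-u'\|_{C^2}\le C\|b\|_{L^\infty}.
\]
Hence $\|b(t)\|_{L^\infty}\le C\|b(0)\|_{L^\infty}$, which gives uniqueness and \eqref{eq:stability}. Existence and continuity in $\calX^1$ follow from the density of smooth data and the formula $B(t)=(DX_t\,B_0)\circ X_t^{-1}$.
\end{proof}

\section{Generic Absence of Equilibria}\label{sec:static}
In this section we prove Theorem \ref{thm:main}. Unless stated otherwise, the perturbations below preserve the mean on $\T^3$, so the zero-mean case is covered at the same time.

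\subsection{Outline of the Proof Strategy}
The set $\overline\calE\setminus\calE$ is nowhere dense, so there are two cases to consider.

\medskip
\noindent\textbf{Case 1: $B\in\calE$.}
We create a tube of closed lines whose period is constant on part of the tube, but not on all of it. This field is a limit of fields that are ergodic in the tube. For those, any equivalent equilibrium solves $\curl V=\lambda V$ there, with $\lambda$ constant. By compactness the same holds in the limit. The period is then an analytic function, which is a contradiction.

\medskip
\noindent\textbf{Case 2: $B\in\calH:=\calX\setminus\overline\calE$.}
We do not know whether this open set is empty. We show that a generic field in $\calH$ has no first integral. As in \cite{AKh,EP}, an equivalent equilibrium is then a \emph{Beltrami field}: $\curl V=\lambda V$ in all of $M$, with $\lambda$ constant. Beltrami fields form countably many finite-dimensional families. On the other hand, a single zero or closed line carries infinitely many independent invariants.

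\subsection{Notations and Technical Lemmas}
The three lemmas of this subsection are needed for Case 2. We recall Peixoto's theorem \cite{Pe}: on a closed orientable surface, Morse--Smale fields are open and dense among smooth fields. Such a field has finitely many zeros and closed orbits, all hyperbolic, and every orbit converges to one of them.

\begin{lem}\label{lem:generic}
Let $\calG$ be the set of $B\in\calX$ such that $\nabla B$ is invertible at every zero and $B|_{\p M}$ is Morse--Smale. Then $\calG$ is open and dense.
\end{lem}
\begin{proof}
Openness is clear. Let $d$ be a smooth function with $d=0$ and $\nabla d=n$ on $\p M$. If $Z$ is tangent to $\p M$ and $\tilde Z$ extends it, then $\curl(d\,\tilde Z\times\nabla d)$ belongs to $\calX$ and equals $Z$ on $\p M$. So every small perturbation of $B|_{\p M}$ comes from a small perturbation of $B$.

We may therefore assume that $B|_{\p M}$ is Morse--Smale and that its linearization has nonzero trace at each zero. The third eigenvalue of $\nabla B$ is minus this trace, so $\nabla B$ is invertible at the boundary zeros. The other zeros then lie in a compact subset of the interior. Choose finitely many divergence-free fields, supported in interior balls, that span $\R^3$ at every point near this set. By parametric transversality, adding a generic small combination of them makes all zeros nondegenerate.
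\end{proof}

Fix an integer $m\ge1$ and put $k=6m+1$. An \emph{$m$-admissible orbit} $\Gamma$ of $B$ is either a hyperbolic closed line, or a zero at which $\nabla B$ has real eigenvalues $\mu_1>\mu_2>\mu_3$ such that
\[
\textstyle\sum n_i\mu_i\neq0\quad\text{for all integers $n_1,n_2,n_3$, not all equal, with }\sum|n_i|\le k+1 .
\]
The orbit may lie on $\p M$. By the implicit function theorem, it continues uniquely to an $m$-admissible orbit $\Gamma'$ of each nearby $B'\in\calX$. The next lemma records what we need from the classical normal forms \cite{Br,SM}.

\begin{lem}\label{lem:invariants}
To each $m$-admissible orbit one can assign a vector $\calI(B,\Gamma)\in\R^m$ with the following properties.
\begin{enumerate}
\item $\calI(h_*B,h(\Gamma))=\calI(B,\Gamma)$ for every smooth volume-preserving diffeomorphism $h$.
\item Near $B$, the map $B'\mapsto\calI(B',\Gamma')$ is Lipschitz for the $C^{k+2}$ norm, and it sends open subsets of $\calX$ to open sets.
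\end{enumerate}
\end{lem}
\begin{proof}
At a zero we work with the field itself and put $w=x_1x_2x_3$. At a closed line we work with the return map and put $w=x_1x_2$. Choose volume-preserving (respectively, area-preserving) coordinates that diagonalize the linear part. If $\Gamma\subset\p M$, we first flatten the boundary. Since it is invariant, it becomes a coordinate plane (respectively, a coordinate axis).

Up to order $k$, the only resonant monomials are $w^lx_i\p_i$. The homological operator is diagonalizable. It preserves the space of homogeneous divergence-free polynomial fields of each degree, and also the subspace of those tangent to a given coordinate plane or axis. Hence the non-resonant terms can be removed, degree by degree, using time-one maps of such fields. These maps preserve both the volume and the boundary. Up to order $k$ we arrive at
\[
\dot x_i=x_iU_i(w)\ \text{ with }\ U_1+U_2+U_3=0,\qquad\text{respectively}\qquad (x_1,x_2)\mapsto\big(x_1U_1(w),\,x_2/U_1(w)\big),
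\]
where $U_1(0)=\mu_1$ in the first case and $|U_1(0)|>1$ in the second. Write $U_1=\sum c_lw^l$ and define
\[
\calI(B,\Gamma):=(c_2,c_4,\dots,c_{2m}).
\]

Consider a change of variables of Jacobian $\pm1$ between two such forms. Its linear part is diagonal. It has no non-resonant terms up to order $k$, since the lowest one would lie in the kernel of the homological operator. So, to this order, it reads $x_i\mapsto x_iC_i(w)$. It sends $w$ to $W(w)=w\prod C_i(w)$, and its Jacobian is $W'(w)$. Hence $W=\pm w$. Since $w$ is conserved by the normal form, $U_1(w)$ is replaced by $U_1(\pm w)$. The even coefficients are therefore invariant, which proves the first statement.

By construction, $\calI$ is a smooth function of the $k$-jet of the field at the zero, respectively of the $k$-jets of the return map and the flux form. This gives the Lipschitz bound. For openness, take normal coordinates for any $B'$ near $B$, a cut-off $\chi$ equal to $1$ near the origin, and set
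\[
a=\chi(x)\,x_1x_2\sum_{l=1}^m\eps_lw^{2l},\qquad Y=(\p_2a)\,\p_1-(\p_1a)\,\p_2 .
\]
The field $Y$ is divergence-free and tangent to all coordinate planes or axes. Near the origin it equals $g(w)(x_1\p_1-x_2\p_2)$, where $g=\sum(2l+1)\eps_lw^{2l}$. At a zero, adding $Y$ to $B'$ replaces $U_1$ by $U_1+g$. At a closed line, we add $\zeta'(t)Y$ in a flow box as in Lemma \ref{lem:box}, and this replaces $U_1$ by $U_1e^{g}$. In both cases the new field lies in $\calX$, and $(\eps_l)\mapsto\calI$ has an invertible triangular derivative at $0$.
\end{proof}

Let $\calB_N$ be the set of Beltrami fields $V\in\calX$ with $|\lambda|\le N$ and $\|V\|_{L^2}\le N$.

\begin{lem}\label{lem:beltrami}
For each $N$ there is an $m$ such that
\[
Z_N:=\{\calI(V,\Gamma):\ V\in\calB_N,\ \Gamma\text{ an $m$-admissible orbit of }V\}
\]
is meager in $\R^m$.
\end{lem}
\begin{proof}
For $W\in\calX$ we have the div--curl estimate $\|W\|_{H^{s+1}}\le C_s(\|\curl W\|_{H^s}+\|W\|_{L^2})$. It shows that $\calB_N$ is compact in $\calX$. Applied to $\curl(V-V')=\lambda(V-V')+(\lambda-\lambda')V'$, it gives
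\[
\|V-V'\|_{H^s}\le C_{s,N}\big(\|V-V'\|_{L^2}+|\lambda-\lambda'|\big),\qquad V,V'\in\calB_N .
\]
By Rellich's theorem there is a finite-rank projection $\Pi$ of $L^2$ with $\|W-\Pi W\|_{L^2}\le(2C_{1,N})^{-1}\|W\|_{H^1}$. Absorbing this term, we find for every $s$ that
\[
\|V-V'\|_{H^s}\le C'_{s,N}\big(\|\Pi V-\Pi V'\|_{L^2}+|\lambda-\lambda'|\big).
\]
So, in every $C^r$ norm, $\calB_N$ is a Lipschitz image of a compact subset of $\R^{q}$. Here $q=\operatorname{rank}\Pi+1$ does not depend on $r$. Take $m=q+1$.

Describe a pair $(V,\Gamma)$ by $V$, a point of $\Gamma$ and, for a closed line, its period. These data form a separable metric space. By Lemma \ref{lem:invariants}, each of its points has a neighborhood on which the values of $\calI$ lie in a Lipschitz image of a compact subset of $\R^q$. Such an image is a compact null subset of $\R^m$. Countably many of these neighborhoods cover the space.
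\end{proof}

\subsection{Proof of a Key Lemma}
We now turn to Case 1.

\begin{lem}[Key Lemma]\label{lem:key}
For any $N$ and $\omega$, the set $\calC(N,\omega)$ contains no nonempty open subset of $\calE$.
\end{lem}

The proof rests on two propositions. The first produces the tube.

\begin{prop}\label{prop:tube}
Every nonempty open subset of $\calE$ contains a field $B$ with an invariant solid torus $D\times\R/\Z$ in the interior of $M$, on which $B=\tau(z)^{-1}\p_s$. The period $\tau$ is constant near $\p D$, but not constant on $D$.
\end{prop}

The second is a low-regularity version of Arnold's remark that an ergodic equilibrium is a Beltrami field \cite{AKh}.

\begin{prop}\label{prop:ergodic}
Let $S$ be an open invariant subset of the interior of $M$ on which $B\in\calX$ has no zeros and its flow is ergodic. If $V=h_*B$ is an equilibrium, then $\curl V=\lambda V$ on $h(S)$ for a constant $\lambda$.
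\end{prop}

We also use a theorem of Anosov and Katok \cite{AK}; see \cite[Sections 2.3 and 3.2]{FK}. It provides ergodic area-preserving $C^\infty$ diffeomorphisms $f_n$ of a closed round disk, converging to the identity in $C^\infty$, such that each $f_n$ agrees with a rotation to infinite order along the boundary circle.

\begin{proof}[Proof of Lemma \ref{lem:key}]
Suppose that a nonempty open set $\calU\subset\calE$ lies in $\calC(N,\omega)$, and take $B\in\calU$ as in Proposition \ref{prop:tube}. By Moser's theorem we may assume that $D$ is round and that the flux form on it is the standard area form. Let $D'$ be a slightly smaller concentric open disk, so that $\tau$ is constant near $\p D'$ but not on $D'$. Put $S=D'\times\R/\Z$.

Place the maps $f_n$ on $\overline{D'}$, and extend them to $D$ by cutting off the rotation angle radially. Lemma \ref{lem:box} gives fields $B_n\to B$ whose return map on $D'$ is $f_n$. Let $S_n$ be the union of the lines of $B_n$ through $D'$. It is open and invariant, and every compact subset of $S$ lies in $S_n$ for large $n$. The flow on $S_n$ is a suspension of $f_n$, so it is ergodic.

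For large $n$ we have $B_n\in\calU$. Let $V_n=(h_n)_*B_n$ be the corresponding equilibria, and let $V=h_*B$ be a limit given by Lemma \ref{lem:compact}. By Proposition \ref{prop:ergodic},
\[
\curl V_n=\lambda_nV_n\quad\text{on }h_n(S_n).
\]
The set $O=h(S)$ is open and connected. Since $h_n^{-1}\to h^{-1}$ uniformly, every compact subset of $O$ lies in $h_n(S_n)$ for large $n$. The field $V$ does not vanish identically on $O$, since otherwise \eqref{eq:push} would make $h$ constant along the lines of $B$ in $S$. Choose a test field $\xi$ supported in $O$ with $\int V\cdot\xi\ne0$. The identity
\[
\lambda_n\int V_n\cdot\xi=\int V_n\cdot\curl\xi
\]
shows that $\lambda_n$ converges to some $\lambda$. Hence $\curl V=\lambda V$ and $-\Delta V=\lambda^2V$ in $O$. In particular, $V$ is real analytic there.

Both $h$ and $V\circ h$ are now continuous on $S$. So \eqref{eq:push} says that $t\mapsto h(\phi_t(a))$ is an integral curve of $V$ for every $a\in S$. Thus $V$ has no zeros in $O$, its flow $\psi_t$ on $O$ is complete and analytic, and
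\[
\psi_{T(x)}(x)=x,\qquad\text{where } T:=\tau\circ h^{-1}\text{ is continuous}.
\]
Fix $x_0\in O$. The analytic function $(t,x)\mapsto(\psi_t(x)-x)\cdot V(x_0)$ has $t$-derivative $|V(x_0)|^2\neq0$ at $(T(x_0),x_0)$. By the implicit function theorem, $T$ is analytic near $x_0$. But $T$ is constant on a nonempty open subset of the connected set $O$, and it is not constant on $O$. This is a contradiction.
\end{proof}

It remains to prove the two propositions.

\subsubsection{Proof of Proposition \ref{prop:tube}}
We make finitely many arbitrarily small perturbations. The first step is a version of the periodic spot construction of Gelfreich \& Turaev \cite{GT}.

\emph{Step 1: a tube of closed lines.} Let $G$ be the return map at an elliptic line. We modify it by means of Lemma \ref{lem:box}. First we arrange that the multipliers are not roots of unity. By the Birkhoff normal form \cite{SM} and Borel's lemma, there are smooth area-preserving coordinates in which $G=G_0\circ\Psi_0$. Here $\Psi_0-\mathrm{id}$ vanishes to infinite order at $0$, and
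\[
G_0(\theta,\rho)=(\theta+\nu(\rho),\rho),\qquad \theta=\arg z,\quad \rho=|z|^2/2 .
\]
Cut off the generating function of $\Psi_0^{-1}$ to a disk of radius $r$. By flatness, the resulting map tends to the identity in $C^\infty$ as $r\to0$. So we may assume that $G=G_0$ near $0$. After composing with a small twist, we may also assume that $\nu'(0)\ne0$.

Choose a small $\rho_0>0$ with $\nu'(\rho_0)\neq0$ such that the rotation $R$ by the angle $\nu(\rho_0)$ has finite order $q$. Write $\Phi_H$ for the time-one map of a Hamiltonian $H$. Then $G=R\circ\Phi_{H_0}$, where $H_0(\rho)=\int_{\rho_0}^\rho(\nu-\nu(\rho_0))$. By the Morse lemma, $H_0=\pm P^2/2$ for a local coordinate $P=P(\rho)$. With $Q=\theta/P'(\rho)$, the coordinates $(Q,P)$ are area-preserving near the point $z_0$ given by $(\theta,\rho)=(0,\rho_0)$.

Let $H_1$ be an $R$-invariant function, supported near the $R$-orbit of $z_0$ and equal to $\pm Q^2/2$ near $z_0$, with the same sign as above. Replace $G$ by $R\circ\Phi_{H_0+\eps^2H_1}$, where $\eps=2\pi/(lq)$ and $l$ is a large integer. The two factors commute. Near $z_0$ the Hamiltonian is a harmonic oscillator of period $lq$. So all points close to $z_0$, except $z_0$ itself, have minimal period $lq$. The field lines through a small disk around such a point are closed and fill a solid torus.

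\emph{Step 2: constant period.} Let $\tau_0$ be the period function on a cross-section of this torus. If it is constant, we go to Step 3. Otherwise, near a point where $d\tau_0\neq0$, choose area-preserving coordinates $(x,y)$ centered at that point in which $\tau_0=c+y$. Apply Lemma \ref{lem:box} with a map $\Psi$ that equals the rotation by $2\pi/l$ near the origin, with $l$ large and the angle cut off radially. The return map becomes $\Psi$, and the return time becomes $\tau_0\circ\Psi$. Near the origin, the time needed for $l$ returns is
\[
\sum_{i=1}^l\tau_0(\Psi^i(z))=lc .
\]
Take a small disk $D$ near the origin whose $l$ iterates are disjoint. It sweeps out a solid torus of closed lines, all with the same period.

\emph{Step 3: a bump in the period.} Let $T_0$ be the common period. In the coordinates $(z,s)\mapsto\phi_{sT_0}(z)$ on $D\times\R/\Z$, we have $B=T_0^{-1}\p_s$ and $\mathrm{vol}=T_0\,ds\wedge\beta$. Add the divergence-free field $b(z)\p_s$, where $b\not\equiv0$ is small, vanishes near $\p D$, and satisfies $\int_Db\,\beta=0$. The last condition preserves the flux through the tube, and hence the mean. Then $\tau=(T_0^{-1}+b)^{-1}$ is as required. \qed

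\subsubsection{Proof of Proposition \ref{prop:ergodic}}
Suppose that $g\in L^2$ and $\dv(gV)=f\in L^1$. Since $V\in H^1$, the commutator lemma of DiPerna \& Lions \cite[Lemma II.1]{DL} shows that the mollifications of $g$ satisfy $V\cdot\nabla g_\eps\to f$ in $L^1_{\rm loc}$. Insert $\varphi=g_\eps$ in \eqref{eq:push}. As $h$ preserves volume, the limit gives $B\cdot\nabla(g\circ h)=f\circ h$. Put $c_a(t)=h(\phi_t(a))$. For almost every $a$, the function $g\circ c_a$ therefore has an absolutely continuous representative, and
\begin{equation}\label{eq:chain}
\frac{d}{dt}\,g(c_a(t))=f(c_a(t)).
\end{equation}

Let $J=\curl V$. Since $\nabla p=J\times V\in L^{3/2}$, we have $p\in L^3$ and $\dv(pV)=V\cdot\nabla p=0$. By \eqref{eq:chain} and ergodicity, $p$ is constant on the open set $h(S)$. Hence $J\times V=0$ almost everywhere in $h(S)$.

Next, $\dv(V_iV)=V\cdot\nabla V_i$, and the equation $\curl(J\times V)=0$ reads $\dv(J_iV)=J\cdot\nabla V_i$. Both right-hand sides are in $L^1$. By \eqref{eq:chain}, for almost every $a\in S$ both $V\circ c_a$ and $J\circ c_a$ solve the linear system
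\[
\dot\xi=\nabla V(c_a(t))\,\xi ,
\]
whose coefficients are locally integrable by Fubini's theorem. The curve $c_a$ is not constant, and $\dot c_a=V\circ c_a$ by \eqref{eq:push}. So $V\circ c_a$ is a nontrivial solution and never vanishes. The solution $J\circ c_a$ is parallel to it, hence a constant multiple of it by uniqueness. Thus $\lambda=J\cdot V/|V|^2$ is defined almost everywhere on $h(S)$, $J=\lambda V$ there, and $\lambda\circ h$ is invariant. By ergodicity, $\lambda$ is constant. \qed

\subsection{Proof of Theorem \ref{thm:main}}
\noindent\textbf{Case 1: $B\in\calE$.}
By Lemmas \ref{lem:compact} and \ref{lem:key}, each set $\calC(N,\omega)\cap\calE$ is nowhere dense. Taking $\omega(r)=Nr^{1/N}$ and the union over integers $N$ proves the second statement of the theorem. It also proves the first statement within $\calE$.

\medskip
\noindent\textbf{Case 2: $B\in\calH$.}
By Lemma \ref{lem:generic} we may assume that $B\in\calG$. Suppose that $V=h_*B$ is an equilibrium, with $h$ smooth.

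\emph{Step 1: there are no first integrals.} Let $f$ be continuous on $M$, smooth away from the zeros of $B$, and constant along field lines. We claim that $f$ is constant. Since $B\in\calG$, the function $f$ takes finitely many values on $\p M$ and at the zeros. If $f$ is not constant, Sard's theorem gives a regular value $c$ in its range that differs from these. A component $\Sigma$ of $f^{-1}(c)$ is a closed orientable surface with a nowhere vanishing tangent field, so it is a torus.

On a product neighborhood of $\Sigma$ we can write $\beta=df\wedge\eta$, where $\eta|_\Sigma$ is closed and nowhere zero. Choose a small closed $1$-form $\eta'$ on $\Sigma$ such that $\eta|_\Sigma+\eta'$ has rational periods. Add to $\beta$ the exact form $\chi(f)\,df\wedge\eta'$, where $\chi$ is supported near $c$, $\chi(c)=1$ and $\int\chi=0$. The new field is arbitrarily close to $B$. Its lines on $\Sigma$ are components of the fibers of a submersion onto a circle, so they are closed. It still has the first integral $f$, with $df\ne0$ on $\Sigma$, so these lines have multiplier $1$. By \eqref{eq:nonhyp} we get $B\in\overline\calE$, a contradiction.

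\emph{Step 2: $V$ is a Beltrami field.} Step 1 applied to $p\circ h$ shows that $J\times V=0$, where $J=\curl V$. Away from the zeros, $J=\lambda V$ with $\lambda$ smooth and $V\cdot\nabla\lambda=\dv J=0$. At a zero $x_0$, the matrix $L=\nabla V(x_0)$ is invertible. Expanding $J\times V=0$ to first order gives $J(x_0)=0$. The second order gives $\nabla J(x_0)y\times Ly=0$ for all $y$, so $\nabla J(x_0)=\lambda_0L$ for some number $\lambda_0$. Since $|V(x)|\gtrsim|x-x_0|$ near $x_0$, we get $\lambda(x)\to\lambda_0$ as $x\to x_0$. Step 1 applied to $\lambda\circ h$ now shows that $\lambda$ is constant.

\emph{Step 3: $B$ has a zero or a hyperbolic closed line.} If $\p M\neq\varnothing$, this follows from the Morse--Smale property. Let $M=\T^3$ and suppose that $V$ has no zeros.

If $\lambda\neq0$, the $1$-form dual to $V$ is a contact form with Reeb field $V/|V|^2$, as observed in \cite{EG}. By Taubes' theorem \cite{Ta}, every Reeb field on a closed oriented three-manifold has a closed orbit. So $B$ has a closed line, which is hyperbolic by \eqref{eq:nonhyp}.

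If $\lambda=0$, then $V$ is a nonzero constant. This is impossible if $B$ has zero mean, since exactness of the flux form is preserved by $h$. In the full space $\calX$, it would make $B$ a limit of fields $(h^{-1})_*V'$ with $V'$ constant and rational. Their lines are closed and non-hyperbolic, which contradicts $B\in\calH$.

\emph{Step 4: conclusion.} Let $\mathcal O$ be the open set of fields in $\calG\cap\calH$ with a zero or a hyperbolic closed line. Let $\calP_N$ be the set of fields in $\mathcal O$ that are smoothly equivalent to an element of $\calB_N$. By Steps 2 and 3, it remains to show that each $\calP_N$ is meager. Since $\calX$ is separable, it suffices to find, inside any nonempty open $\calU\subset\mathcal O$, a nonempty open set in which $\calP_N$ is meager. Take $m$ from Lemma \ref{lem:beltrami}.

At a zero of a Beltrami field the curl vanishes, so the gradient is symmetric and has real eigenvalues. Hence, if some field in $\calU$ has a zero with non-real eigenvalues, a neighborhood of it misses $\calP_N$. Otherwise, some field in $\calU$ has an $m$-admissible orbit. Indeed, a hyperbolic closed line is one, and a zero becomes one after a small change of its linear part. Let $\calU'\subset\calU$ be a small neighborhood of this field. By Lemma \ref{lem:invariants}, $\calI$ is a continuous open map on $\calU'$, and
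\[
\calP_N\cap\calU'\subset\calI^{-1}(Z_N).
\]
The preimage of a meager set under a continuous open map is meager. This completes the proof. \qed

\section{Generic Growth of the Current}\label{sec:current}
In this section we prove Theorem \ref{thm:current}. By Lemma \ref{lem:energy}, the sets
\[
\calF_N:=\Big\{B_0\in\calX^1:\ \sup_{t\ge0}\|j(t)\|_{L^2}\le N\Big\}
\]
are closed, and their union contains every datum for which the theorem fails. We must show that they have empty interior.

The first step turns a bound on the current into a bound on the flow maps. Detecting Lagrangian deformation by a high-frequency perturbation is an idea used for the Euler equations in \cite{BL}. For Baire category arguments in that setting, see \cite{DE}.

\begin{lem}\label{lem:flow}
Suppose that $\calF_N$ contains a ball of radius $3\eps$. Then for all data in the concentric ball of radius $\eps$ and all $t\geq0$, the maps $X_t$ and $X_t^{-1}$ have a common modulus of continuity $\omega$.
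\end{lem}
\begin{proof}
Fix such a datum $B_0$ and a time $t$, and write $X=X_t$ and $F=DX$. Let $k\in\Z^3\setminus\{0\}$ and let $v\perp k$ be a unit vector. The data
\[
B_0^n(a)=B_0(a)+\frac{\eps}{n|k|}\,v\sin(nk\cdot a)
\]
belong to $\calF_N$. By \eqref{eq:stability}, their flow maps satisfy $X^n\to X$ in $C^2$. Differentiating $B^n(t)\circ X^n=DX^n\,B_0^n$, we obtain, uniformly in $a$,
\[
\nabla B^n(t)\circ X^n=\nabla B(t)\circ X+\eps\cos(nk\cdot a)\,FEF^{-1}+o(1),\qquad E=v\otimes k/|k| .
\]
On the torus $\|\nabla B\|_{L^2}=\|j\|_{L^2}$. Taking $L^2$ norms and letting $n\to\infty$ gives
\[
\|FEF^{-1}\|_{L^2}\le2\sqrt2\,N/\eps .
\]
The matrices $E$ and the identity span all $3\times3$ matrices. In the Frobenius norm, $\sum_{i,l}|F(e_i\otimes e_l)F^{-1}|^2=|F|^2|F^{-1}|^2$. Hence $\int|F|^2|F^{-1}|^2\le C(N,\eps)$.

Let $s_1\ge s_2\ge s_3$ be the singular values of $F$. Since $s_1s_2s_3=1$, we have $(s_1/s_3)^2\ge\max(s_1^3,s_3^{-3})$. As $X$ preserves volume, it follows that
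\[
\int_{\T^3}|DX|^3+|D(X^{-1})|^3\le C(N,\eps).
\]
We finish with the classical oscillation estimate for homeomorphisms \cite{Ge}. Lift $X$ to $\R^3$, and let $d(r)$ be the diameter of the image of the ball $\{|a-a_0|\le r\}$. Since $X$ is a homeomorphism, this diameter is attained on the boundary sphere. For $r\le\rho\le1$, Morrey's inequality on the sphere of radius $\rho$ gives
\[
d(r)^3\le d(\rho)^3\le C\rho\int_{|a-a_0|=\rho}|DX|^3 .
\]
Dividing by $\rho$ and integrating, we get $d(r)^3\log(1/r)\le C(N,\eps)$. The same argument applies to $X^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:current}]
Suppose that $\calF_N$ has nonempty interior, and let $\calU$ be the smaller ball in Lemma \ref{lem:flow}. Let $B_0\in\calU$. By \eqref{eq:energy} there are times $t_n\to\infty$ with $\delta(t_n)\to0$. The fields $B(t_n)=(X_{t_n})_*B_0$ are bounded in $H^1$ by a constant $N'$ that is uniform over $\calU$. Since $B\cdot\nabla B=\curl B\times B+\nabla|B|^2/2$, Lemma \ref{lem:compact} applies. It gives $\calU\subset\calC(N',\omega)$.

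Ara\'ujo \& Bessa \cite[Theorem B]{AB} proved that every non-Anosov $C^1$ divergence-free field on a closed three-manifold is a $C^1$ limit of divergence-free fields with an elliptic closed orbit. There are no Anosov flows on $\T^3$, because its fundamental group does not grow exponentially \cite{PT}. Elliptic orbits persist under $C^1$ perturbations, and smooth fields are dense in $\calX^1$. Hence $\calU\cap\calE$ is a nonempty open subset of $\calE$. This contradicts the Key Lemma \ref{lem:key}.
\end{proof}

\section{Growth Rate near a Spiral Null}\label{sec:rate}
In this section we prove Theorem \ref{thm:rate}. It is known in solar physics that spiral nulls are incompatible with equilibrium \cite{PNSP}. We turn this obstruction into a lower bound for the dissipation.

\begin{proof}[Proof of Theorem \ref{thm:rate}]
Fix $t$ and put $K=K(t)=\|B(t)\|_{C^{1,\alpha}}$. The null is carried by the flow to a point $x$, where $L=\nabla B(t,x)$ is conjugate to its initial value. So $L^2$ has the eigenvalue $(a+ib)^2$. Pairing with a unit eigenvector and taking imaginary parts, we see that the antisymmetric part $A$ of $L^2$ satisfies $|A|\ge2|ab|$. For $|y|\le1$, Taylor's formula gives
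\[
|(B\cdot\nabla B)(x+y)-L^2y|\le CK^2|y|^{1+\alpha}.
\]
Let $\chi\ge0$ be a radial bump function supported in the unit ball. For $r\le1$, the field $\xi(x+y)=\chi(y/r)Ay/|A|$ is divergence-free and satisfies $\|\xi\|_{\dot H^\gamma}\le Cr^{5/2-\gamma}$. By radial symmetry, $\int L^2y\cdot\xi\,dy=c|A|r^5$ with $c>0$. Therefore
\[
2c|ab|\,r^5-CK^2r^{5+\alpha}\le\int(B\cdot\nabla B)\cdot\xi\le Cr^{5/2-\gamma}\,\delta(t)^{1/2}.
\]
Take $r=c_1K^{-2/\alpha}$, with $c_1>0$ small depending on $a$, $b$ and $\alpha$. This is allowed because $K\geq|a+ib|$. We obtain
\[
\delta(t)\ge c_2\,K(t)^{-1/\sigma},\qquad \sigma:=\frac{\alpha}{10+4\gamma}.
\]
If $K(t)\le Ct^\sigma$ for all large $t$, then $\delta(t)\gtrsim1/t$, which contradicts \eqref{eq:energy}. Hence $\limsup_{t\to\infty}t^{-\sigma}K(t)=\infty$. The Schauder estimate $K(t)\le C(\|j(t)\|_{C^\alpha}+\|B_0\|_{L^2})$ finishes the proof.
\end{proof}

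\end{document}
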